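\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\boC}{\mathcal{C}}
\newcommand{\boE}{\mathcal{E}}
\newcommand{\boG}{\mathcal{G}}
\newcommand{\boO}{\mathcal{O}}
\newcommand{\boR}{\mathcal{R}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\be}{\mathbf{e}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sech}{sech}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{step}{Step}
\theoremstyle{definition}
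\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title{Asymptotic stability at critical regularity for dark solitons of the Landau-Lifshitz equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the sharp Sobolev threshold for the asymptotic stability of the solitons of the one-dimensional easy-plane Landau-Lifshitz equation
$$\partial_t m+m\times(\partial_{xx}m-m_3e_3)=0 .$$
Every soliton, the black one included, is asymptotically stable at the scaling-critical regularity $H^{1/2}$. None is asymptotically stable in $H^s$ for $s<1/2$, although orbital stability still holds at the $L^2$ level. In fact, the perturbation only has to be small in a local BMO sense. It may be discontinuous, of infinite energy, and arbitrarily large in $L^2$. The solution converges strongly in a subsonic cone, at the regularity of its initial datum, to a soliton moving on a straight line. The proof uses the canonical factorization of the transmission coefficient of the Lax operator. It also shows that all the limit profiles of an arbitrary $H^{1/2}$ solution are pure multi-solitons.
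\end{abstract}

\section{Introduction}

This paper deals with the Landau-Lifshitz equation with an easy-plane anisotropy,
\begin{equation}\tag{LL}\label{LL}
\partial_t m+m\times(\partial_{xx}m-m_3e_3)=0,
\end{equation}
where $m=(m_1,m_2,m_3):\R\times\R\to\S^2$ is the magnetization of a ferromagnetic wire and $e_3=(0,0,1)$. The energy is
$$E(m):=\frac12\int_\R\big(|\partial_xm|^2+m_3^2\big),$$
and $\boE$ denotes the set of maps of finite energy. The equation is invariant under translations and under the group $\boO:=\{R\in SO(3):Re_3=\pm e_3\}$. We write $\check m:=m_1+im_2$, and $m_\theta$ for the image of $m$ under the rotation of angle $\theta$ around $e_3$. For $|c|<1$, the dark soliton of speed $c$ is the solution $u_c(x-ct)$, with
$$u_c(x):=\big(c\sech(kx),\ \tanh(kx),\ k\sech(kx)\big),\qquad k:=\sqrt{1-c^2}.$$

Bahri \cite{Bahri1} proved that $u_c$ is asymptotically stable in $\boE$ when $c\neq0$. If $m^0$ is close to $u_c$ for the distance
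$$d_\boE(f,g):=|\check f(0)-\check g(0)|+\|f'-g'\|_{L^2}+\|f_3-g_3\|_{L^2},$$
then $m_{\theta(t)}(\cdot+b(t),t)$ converges weakly to some $u_{c^*}$, with $b'(t)\to c^*$ and $\theta'(t)\to0$. The principal part of \eqref{LL} has a scaling which preserves the norms of $\dot H^{1/2}$, $L^\infty$ and BMO, so the energy space lies half a derivative above the critical level. Our purpose is to find how rough the perturbations can be.

For an interval $I$ and a map $f:\R\to\R^3$, we set
$$N_s(f;I)^2:=\int_If_3^2+\iint_{x,y\in I,\ |x-y|\leq1}\frac{|f(x)-f(y)|^2}{|x-y|^{1+2s}}\,dx\,dy\qquad(0<s<1).$$
For $s=0$ we omit the denominator, and for $s=1$ we replace the double integral by $\int_I|f'|^2$. The analogue of the energy space at regularity $H^s$ is
$$\boE^s:=\{m:\R\to\S^2:\ N_s(m;\R)<\infty\},\qquad d_s(f,g):=\|f-g\|_{L^2(-1,1)}+N_s(f-g;\R).$$
In particular $\boE^1=\boE$. We measure smallness with a weaker distance. Writing $f_I$ for the mean of $f$ on $I$, we set
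\begin{gather*}
\osc_\eta(f):=\sup_{|I|\leq\eta}\frac1{|I|}\int_I|f-f_I|,\\
d_*(f,g):=\|f-g\|_{L^1(-1,1)}+\sup_{x\in\R}\|f_3-g_3\|_{L^1(x,x+1)}+\osc_1(f-g).
\end{gather*}
The Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:osc}
\osc_\eta(f)^2\leq\iint_{|x-y|\leq\eta}\frac{|f(x)-f(y)|^2}{|x-y|^2}\,dx\,dy .
\end{equation}
Hence $d_*\leq Cd_{1/2}\leq C'd_\boE$. We also have $d_*(f,g)\leq5\|f-g\|_{L^\infty}$.

Theorem \ref{thm:flow} below extends the flow of \eqref{LL}, by continuity for $d_0$, to a set $\boR$ with $\boE^{1/2}\subset\boR\subset\boE^0$. By a solution we mean an orbit of this flow. For a datum in $\boE^{1/2}$, it solves \eqref{LL} in the sense of distributions. For a datum in $\boE$, it is the unique weak solution of bounded energy. Our main result reads as follows.

\begin{thm}\label{thm:main}
Let $c\in(-1,1)$ and $|c|<\gamma<1$. There exists $\delta>0$, depending only on $c$ and $\gamma$, with the following property. Let $0\leq s\leq1$, and let $m^0\in\boE^s$ satisfy
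$$d_*(m^0,u_c)\leq\delta .$$
Then $m^0\in\boR$. There exist $c^*\in(-\gamma,\gamma)$, $b^*\in\R$ and $\theta\in\boC^1(\R,\R)$, with $\theta'(t)\to0$, such that the solution $m$ and the function $b(t):=c^*t+b^*$ satisfy
\begin{equation}\label{eq:loc}
m_{\theta(t)}(\cdot+b(t),t)\to u_{c^*}\quad\text{in }H^s_{\rm loc}(\R)
\end{equation}
and
\begin{equation}\label{eq:cone}
N_s\Big(m_{\theta(t)}(\cdot,t)-u_{c^*}(\cdot-b(t));\,(-\gamma t,\gamma t)\Big)\to0,
\end{equation}
as $t\to+\infty$. Moreover, $c^*\to c$ as $d_*(m^0,u_c)\to0$.
\end{thm}

Every soliton is therefore asymptotically stable in $(\boE^s,d_s)$ for $1/2\leq s\leq1$. The exponent $1/2$ cannot be lowered.

\begin{thm}\label{thm:sharp}
Let $c\in(-1,1)$.

$(i)$ For every $\eps>0$ there exists $\delta>0$ such that, if $m^0\in\boR$ and $d_0(m^0,u_c)\leq\delta$, then
$$\sup_{t\in\R}\ \inf_{y\in\R,\,R\in\boO}d_0\big(Rm(\cdot+y,t),u_c\big)\leq\eps .$$

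$(ii)$ There is a sequence of smooth maps in $\boE$, bounded in $\boE^{1/2}$ and converging to $u_c$ in $\boE^s$ for every $0\leq s<1/2$, with the following property. Let $m$ be the solution issued from any one of these maps. There are no sequences $t_j\to+\infty$, $x_j\in\R$ and $R_j\in\boO$ for which $R_jm(\cdot+x_j,t_j)$ converges to a soliton $u_{c^*}$, even in the sense of distributions.
\end{thm}

\begin{remarks}
$(i)$ The energy is conserved, so the case $s=1$ of Theorem \ref{thm:main} contains the main theorem of \cite{Bahri1}. It also covers the black soliton and gives strong convergence, two points left open there (see also \cite[Section 4.2]{deLaire}). The position is an affine function of time, and $b^*$ is given in terms of spectral data by \eqref{eq:b*}.

$(ii)$ No norm $N_s$ of the perturbation is assumed to be small. For instance, the theorem applies to every measurable $m^0$ such that $m^0-u_c$ is square integrable and small in $L^\infty$.

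$(iii)$ The core of the proof needs no smallness at all. Theorem \ref{thm:profile} and Corollary \ref{cor:cone} below give a form of soliton resolution for all data in $\boE^{1/2}$.

$(iv)$ We obtain no rate of convergence, and we do not claim that $\theta(t)$ has a limit. Unlike the method of \cite{Bahri1}, ours depends on the integrability of \eqref{LL}.
\end{remarks}

The orbital stability in $\boE$ of the solitons with non-zero speed, and of chains of them, is due to de Laire and Gravejat \cite{deLGr}. Bahri extended his theorem to such chains in \cite{Bahri2}. His proofs follow the compactness and rigidity scheme of Martel and Merle \cite{MM}, as adapted to the Gross-Pitaevskii equation in \cite{BGS}; see \cite{GS} for the black soliton of that equation. Still for the Gross-Pitaevskii equation, Holmer and Malik \cite{HM} recently proved strong local convergence in the energy space, and the limit position is identified for localized perturbations in \cite{CJ,HZ}. All these results require finite energy. For Schr\"odinger maps on the circle, Jerrard and Smets \cite{JS} studied the stability of smooth solutions in $L^2$, up to translations.

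We keep from \cite{Bahri1,MM} the idea of classifying limit profiles, but we classify them with the Lax pair of \eqref{LL}, which is classical \cite{FT}. Several other ingredients come from earlier work. The transmission coefficient was used to control low Sobolev norms by Koch and Tataru \cite{KT} and by Killip, Vi\c{s}an and Zhang \cite{KVZ}. The use of the resulting equicontinuity to strengthen a convergence appears in \cite{KV} and, for asymptotic stability, in \cite{HM}. For loop group factorizations and the dressing construction, see \cite{TU}. Splitting the spectral plane according to the sign of a phase is the first step of the method of Deift and Zhou \cite{DZ}, applied to the Landau-Lifshitz equation in \cite{DIP}. Our description of limit profiles is in the spirit of Remling's theorem on reflectionless limits \cite{Rem}. A soliton resolution theorem based on Hardy spaces was proved for the Benjamin-Ono equation in \cite{GGM}.

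The argument runs as follows. The Jost functions and their determinant $a$ are bounded holomorphic functions of the spectral parameter, even for very rough maps. Each zero of $a$, and each point of the real axis, has a speed. Along a ray $x\approx v_0t$, a maximum principle shows that the limit of the left Jost function is divisible by the factor of $a$ which is slower than $v_0$. Likewise, the limit of the right Jost function is divisible by the faster factor. Only the part of speed exactly $v_0$ remains in the profile. Smallness for $d_*$ ensures that there is a single zero with speed in $[-\gamma,\gamma]$. Smallness for $d_s$ with $s<1/2$ does not, because a very narrow breather can travel together with the soliton.

Section 2 states the intermediate results and derives Theorem \ref{thm:main} from them. Section 3 contains the spectral estimates, Section 4 the rigidity results, and Section 5 the proof of Theorem \ref{thm:sharp}. The flow is constructed in the appendix.

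\section{Main steps for the proof of Theorem \ref{thm:main}}

\subsection{The spectral framework}

Let $\HH$ be the open upper half-plane, $\C^*:=\C\setminus\{0\}$ and $\R^*:=\R\setminus\{0\}$. Let $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ be the Pauli matrices. For $y\in\C^3$ we put $\widehat y:=-\frac i2\,y\cdot\sigma$, so that commutators correspond to cross products. For $z\in\C^*$, we set
$$\mu:=\tfrac12(z-z^{-1}),\quad\lambda:=\tfrac12(z+z^{-1}),\quad W:=\diag(\mu,\mu,-\lambda),\quad W^\sharp:=\diag(-\mu\lambda,-\mu\lambda,\mu^2).$$
With $D:=\diag(1,1,-1)$, we have
\begin{equation}\label{eq:Wm}
Wm=\frac z2Dm-\frac1{2z}m=\mu Dm-\frac{m_3}ze_3 .
\end{equation}
The Lax pair is
$$U:=\widehat{Wm},\qquad V:=\widehat{W^\sharp m}-\widehat{Wj},\qquad\text{where }j:=m\times\partial_xm .$$
From the identities $Wy\times Wy'=W^\sharp(y\times y')$, $m\times j=-\partial_xm$ and $\lambda^2-\mu^2=1$, we obtain
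\begin{equation}\label{eq:zc}
\partial_tU-\partial_xV+[U,V]=-\tfrac i2\,W\big(\partial_tm+\partial_xj-m_3\,m\times e_3\big)\cdot\sigma ,
\end{equation}
which vanishes for solutions of \eqref{LL}. The spectral problem is
\begin{equation}\label{eq:sp}
\partial_x\psi=U\psi,\qquad\psi:\R\to\C^2 .
\end{equation}
It makes sense for any measurable $m:\R\to\S^2$. The \emph{direction} of a non-zero solution is $\bn:=\langle\sigma\psi,\psi\rangle/|\psi|^2\in\S^2$. For $z\in\HH$ we have $|\Im\lambda|\leq\Im\mu$, and
\begin{equation}\label{eq:norm}
\partial_x\log|\psi|=\tfrac12\Im(Wm)\cdot\bn\in\big[-\tfrac12\Im\mu,\tfrac12\Im\mu\big].
\end{equation}

\begin{prop}\label{prop:jost}
Let $m\in\boE^0$.

$(i)$ There exist functions $f_\pm(x,z)$, holomorphic in $z\in\HH$, such that $\psi_\pm:=e^{\pm i\mu x/2}f_\pm$ solve \eqref{eq:sp} and $|f_\pm|\to1$ as $x\to\pm\infty$. Each is unique up to a unimodular constant. Their norms are monotone in $x$ and at most $1$. We call $F=F_m:=(f_-,f_+)$ a Jost matrix of $m$.

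$(ii)$ The function $\sigma_1\overline{F(x,1/\bar z)}$ is also a Jost matrix of $m$.

$(iii)$ If $m_n\in\boE^0$ and $m_n\to m$ in $L^2_{\rm loc}$, then along a subsequence
\begin{equation}\label{eq:limF}
F_{m_n}\to F_m\diag(g_-,g_+)\quad\text{locally uniformly on }\R\times\HH,
\end{equation}
where $g_\pm=g_\pm(z)$ are holomorphic and $|g_\pm|\leq1$. If $d_0(m_n,m)\to0$, then $|g_\pm|\equiv1$.
\end{prop}

The function $a=a_m:=\det F$ is the inverse of the transmission coefficient. It does not depend on $x$, and
\begin{equation}\label{eq:a}
|a|\leq|f_\pm|\leq1,\qquad|a(1/\bar z)|=|a(z)| .
\end{equation}
Its zeros are called the \emph{eigenvalues} of $m$. We set
$$A(\kappa):=-\log|a(i\kappa)|,\qquad\omega_m(h):=\sup_{0<h'\leq h}\|m(\cdot+h')-m\|_{L^2(\R)} .$$
The next two results compare these quantities. We write $\Var_I$ for the total variation on $I$.

\begin{prop}\label{prop:coer}
Let $m:\R\to\S^2$ be measurable and $z=i\kappa$, with $\kappa\geq2$. Let $f=e^{\pm i\mu x/2}\psi$, where $\psi\neq0$ solves \eqref{eq:sp}. For every interval $I$,
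\begin{equation}\label{eq:coer}
N_0(m;I)^2\leq C_\kappa\Var_I\log|f|,\qquad\omega_m(2/\kappa)^2\leq\frac C\kappa\Var_\R\log|f| .
\end{equation}
In particular, $\omega_m(2/\kappa)^2\leq CA(\kappa)/\kappa$ for $m\in\boE^0$. Hence, for $0<s<1$ and $0<\eta\leq1$,
\begin{equation}\label{eq:tail}
\iint_{|x-y|\leq\eta}\frac{|m(x)-m(y)|^2}{|x-y|^{1+2s}}\,dx\,dy\leq C\int_{2/\eta}^\infty\kappa^{2s-2}A(\kappa)\,d\kappa .
\end{equation}
\end{prop}

\begin{prop}\label{prop:high}
For $0\leq\gamma<1$, let $\Sigma_\gamma:=\{z\in\HH:|\Re z|\leq\gamma|z|\}$. There exists $\epsilon_\gamma>0$ with the following property. If $m\in\boE^0$, $0<\eta\leq1$ and $\osc_\eta(m)\leq\epsilon_\gamma$, then $m$ has no eigenvalue in $\Sigma_\gamma$ with $|z|\geq1/(\epsilon_\gamma\eta)$. If $\osc_\eta(m)\leq\epsilon_0$, then
\begin{equation}\label{eq:upper}
A(\kappa)\leq C\kappa\,\omega_m(2/\kappa)^2+C\kappa^{-1}\|m_3\|_{L^2}^2\qquad\text{for }\kappa\geq1/(\epsilon_0\eta).
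\end{equation}
\end{prop}

We now recall the canonical factorization (see \cite[Chapter II]{Gar} and \cite[Chapter 1]{deB}). Let $B_w(z):=(z-w)/(z-\bar w)$. If $g\not\equiv0$ is holomorphic on $\HH$ and $|g|\leq1$, then $-\log|g|$ is the sum of the functions $-\log|B_w|$ over the zeros $w$ of $g$, and of the Poisson integral of a unique non-negative measure on $\R\cup\{\infty\}$. We call it the \emph{boundary measure} of $g$. It is additive under products, and it vanishes exactly when $g$ is a Blaschke product. Its atoms at $\infty$ and at $\xi\in\R$ contribute the terms $\tau_\infty\Im z$ and $\tau_\xi\Re\frac i{z-\xi}$, where
\begin{equation}\label{eq:atom}
\tau_\infty(g)=\liminf_{\kappa\to\infty}\frac{-\log|g(i\kappa)|}\kappa,\qquad\tau_\xi(g)=\liminf_{y\to0^+}\big(-y\log|g(\xi+iy)|\big).
\end{equation}
We say that $g$ is \emph{regular} if $g\not\equiv0$ and $\tau_0(g)=\tau_\infty(g)=0$, and we set
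$$\boR:=\{m\in\boE^0:\ a_m\text{ is regular}\}.$$
By \eqref{eq:a}, a map of $\boE^0$ is in $\boR$ if and only if $\liminf A(\kappa)/\kappa=0$. Every $m\in\boE^0$ is the sum of an $L^2$ function and of a function with derivative in $L^2$, so $\omega_m(h)\to0$ as $h\to0$. By \eqref{eq:upper}, $\boR$ thus contains every $m\in\boE^0$ such that
\begin{equation}\label{eq:small}
\osc_\eta(m)\leq\epsilon_0\quad\text{for some }\eta\in(0,1].
\end{equation}
By \eqref{eq:osc}, this includes all of $\boE^{1/2}$.

\begin{prop}\label{prop:comp}
Let $m_n\in\boE^0$, and assume that $|a_{m_n}|\to|a|$ locally uniformly, with $a$ regular. Then a subsequence converges in $L^2_{\rm loc}$ to a map $q\in\boR$, with
$$F_{m_n}\to F_q\diag(g_-,g_+),\qquad|g_\pm|\leq1,\qquad|a|=|g_-g_+a_q| .$$
If $|g_\pm|\equiv1$, the convergence holds for $d_0$.
\end{prop}

\subsection{The flow below the energy space}

Let $\boG$ be the set of holomorphic maps $T:\C^*\to SL_2(\C)$ such that
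$$T(\bar z)^*=T(z)^{-1},\qquad T(1/z)=\sigma_3T(z)\sigma_3,\qquad T(-1)=T(1)^{-1}.$$
The matrices $T(\pm1)$ are diagonal, so $\boG$ is a group. It is closed under locally uniform limits, and its elements are unitary on $\R^*$. We define the phase $\Theta(x,t):=\frac12\mu(x-\lambda t)$. It satisfies
\begin{equation}\label{eq:speed}
\Im\Theta(x,t)=\tfrac12\Im\mu\,\big(x-v(z)t\big),\qquad v(re^{i\beta}):=\frac{r^2+r^{-2}}{r+r^{-1}}\cos\beta .
\end{equation}
We call $v(z)$ the \emph{speed} of $z$. Note that $|v(re^{i\beta})|\geq|\cos\beta|$, with equality when $r=1$. On $\R^*$, we have $|v|\geq1$, and $v$ takes each value at most twice.

For $0<s<1$, a family of maps is \emph{$s$-equicontinuous} if the left-hand side of \eqref{eq:tail} tends to $0$ with $\eta$, uniformly on the family. For $s=1$, we ask instead that $\|f'(\cdot+h)-f'\|_{L^2}\to0$ uniformly as $h\to0$. For such a family $(f_n)$ and for intervals $I_n$ of length at least $1$,
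\begin{equation}\label{eq:upgrade}
N_0(f_n;I_n)\to0\quad\Longrightarrow\quad N_s(f_n;I_n)\to0 .
\end{equation}
For $s<1$, split the double integral at $|x-y|=\eta$. For $s=1$, compare $f_n'$ with its difference quotients, averaged over $\eta/2<\pm h<\eta$.

\begin{thm}\label{thm:flow}
There exists a unique continuous flow $(S_t)_{t\in\R}$ on $(\boR,d_0)$ such that every weak solution of \eqref{LL} with bounded energy is an orbit. It commutes with translations and with $\boO$, and it has the following properties.

$(i)$ Let $m(\cdot,t)=S_tm^0$. The Jost matrices $F(x,t)$ of $m(\cdot,t)$ can be chosen so that, for any two points $(x,t)$ and $(y,t')$,
\begin{equation}\label{eq:fact}
F(x,t)=T\,F(y,t')\,e^{i\Theta(x-y,t-t')\sigma_3}\quad\text{for some }T\in\boG .
\end{equation}
In particular, $a$ is conserved.

$(ii)$ Let $q_n\in\boR$ converge to $q$ in $L^2_{\rm loc}$, with $|a_{q_n}|\to|a|$ locally uniformly and $a$ regular. If $t_n\to t$, then $S_{t_n}q_n\to S_tq$ in $L^2_{\rm loc}$.

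$(iii)$ If $0<s\leq1$ and $m^0\in\boE^s$ satisfies \eqref{eq:small}, the orbit is bounded in $\boE^s$ and $s$-equicontinuous. For $s\geq1/2$, it solves $\partial_tm+\partial_x(m\times\partial_xm)=m_3\,m\times e_3$ in the sense of distributions. For $s=1$, the energy is conserved.
\end{thm}

At an eigenvalue $w$, we have $f_-(0,0,w)=\alpha_wf_+(0,0,w)$ for some $\alpha_w\neq0$. By \eqref{eq:fact} and \eqref{eq:speed},
\begin{equation}\label{eq:norming}
|f_-(x,t,w)|=|\alpha_w|\,e^{-\Im\mu(w)\,(x-v(w)t)}\,|f_+(x,t,w)| .
\end{equation}

\subsection{Limit profiles}

Let $m^0\in\boR$, $t_n\to+\infty$ and $x_n\in\R$. We extract a subsequence so that $x_n/t_n\to v_0\in[-\infty,+\infty]$ and, by Proposition \ref{prop:comp},
\begin{equation}\label{eq:profile}
m(\cdot+x_n,t_n)\to q\ \text{ in }L^2_{\rm loc},\qquad F(\cdot+x_n,t_n)\to F_q\diag(g_-,g_+),\qquad a=g_-g_+a_q .
\end{equation}
We call $q$ a \emph{limit profile}, and we write $F_q=(f_-^q,f_+^q)$. We factor
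$$a=a_<\,a_=\,a_>$$
by distributing the zeros and the boundary measure of $a$ according to whether $v<v_0$, $v=v_0$ or $v>v_0$. This is possible because the measure does not charge $0$ or $\infty$. The following theorem is the heart of the paper.

\begin{thm}\label{thm:profile}
Every limit profile of a solution with datum $m^0\in\boR$ has the following properties.

$(i)$ We have $|g_-|\leq|a_<|$ and $|g_+|\leq|a_>|$ on $\HH$.

$(ii)$ The function $a_q$ is a Blaschke product. Its zeros are simple, and they are eigenvalues of $m^0$ of speed $v_0$. If it has no zero, then $q$ is a constant in $\S^1\times\{0\}$.

$(iii)$ A simple eigenvalue $w$ of $m^0$ is a zero of $a_q$ if and only if $x_n-v(w)t_n$ is bounded.
\end{thm}

In other words, limit profiles carry no radiation: they are pure multi-solitons. In subsonic cones they account for the whole solution.

\begin{cor}\label{cor:cone}
Let $1/2\leq s\leq1$, $m^0\in\boE^s$ and $0<\gamma<1$. There is an integer $J$ with the following property. For every $\eps>0$ there exists $L$ such that, for all large $t$, one can remove from $(-\gamma t,\gamma t)$ at most $J$ intervals of length at most $L$, so that $N_s(m(\cdot,t);I)\leq\eps$ on each remaining interval $I$.
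\end{cor}

\subsection{The spectrum near a soliton}

Let $\Gamma_\pm(x,z)$ be the quotient of the second component of $f_\pm$ by the first. By Proposition \ref{prop:jost} $(ii)$, $|\Gamma_\pm|=1$ when $|z|=1$. Hence, at a simple eigenvalue $w$ on the unit circle, the number
$$\chi(x):=z\,\partial_z\log(\Gamma_+/\Gamma_-)\big|_{z=w}$$
is real and non-zero. An element $R\in\boO$ commutes with $W$, so it acts on $F$ by a constant unitary matrix. It preserves $|f_\pm|$ and $|a|$. It changes each $\Gamma$ into $e^{i\theta}\Gamma$ if $Re_3=e_3$, and into $e^{i\theta}/\Gamma$ otherwise. Thus it preserves $\chi$ in the first case and changes its sign in the second.

The next statement plays the role of a Liouville theorem.

\begin{prop}\label{prop:sol}
Let $|c|<1$ and $z_c:=c+i\sqrt{1-c^2}$. A map $q\in\boE^0$ satisfies $|a_q|=|B_{z_c}|$ if and only if $q=Ru_c(\cdot-y)$ for some $R\in\boO$ and $y\in\R$. In this case, $\chi<0$ if and only if $Re_3=e_3$.
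\end{prop}

\begin{prop}\label{prop:eig}
Let $|c|<\gamma<1$. If $m^0\in\boE^0$ and $d_*(m^0,u_c)$ is small enough, then $m^0$ satisfies \eqref{eq:small} and has exactly one eigenvalue in $\Sigma_\gamma$. This eigenvalue is simple and equal to $z_{c^*}$ for some $c^*\in(-\gamma,\gamma)$, and $\chi<0$. Moreover, $c^*\to c$ as $d_*(m^0,u_c)\to0$.
\end{prop}

\subsection{Proof of Theorem \ref{thm:main}}

We choose $\delta$ by Proposition \ref{prop:eig}, so that $m^0\in\boR$. We set $z_*:=z_{c^*}$, $k^*:=\Im z_*=\Im\mu(z_*)$ and $u:=u_{c^*}$. The speed of $z_*$ is $c^*$. All other eigenvalues, and all points of $\R^*$, satisfy $|v|>\gamma$. Therefore
$$a=a_-\,B_{z_*}\,a_+,$$
where $a_-$ gathers the speeds below $-\gamma$ and $a_+$ those above $\gamma$. We define $b^*$ by
\begin{equation}\label{eq:b*}
e^{k^*b^*}=|\alpha_{z_*}|\,\frac{|a_+(z_*)|}{|a_-(z_*)|}\,\frac{|f_+^u(0,z_*)|}{|f_-^u(0,z_*)|} .
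\end{equation}

\setcounter{step}{0}
\begin{step}
Every limit profile with $x_n=b(t_n)$ is a rotation of $u$ around $e_3$, and $|g_\pm|=|a_\pm|$.
\end{step}

By Theorem \ref{thm:profile}, the functions $g_-/a_-$, $g_+/a_+$ and $a_q/B_{z_*}$ are holomorphic and bounded by $1$. Their product is $1$, so each is unimodular. Proposition \ref{prop:sol} gives $q=Ru(\cdot-y)$. We pass to the limit in \eqref{eq:norming} and use \eqref{eq:b*}. This shows that the ratio $|f_-|/|f_+|$ at $(0,z_*)$ is the same for $q$ as for $u$. A translation by $y$ multiplies this ratio by $e^{k^*y}$, so $y=0$.

The number $\chi$ attached to $m(\cdot,t)$ is continuous in $(x,t)$, by Proposition \ref{prop:jost} $(iii)$ and the continuity of the flow. It never vanishes, so it remains negative. Since $g_\pm(z_*)\neq0$, the functions $\Gamma_\pm$ at $(x_n,t_n)$ converge near $z_*$ to those of $q$. Hence $\chi\leq0$ for $q$, and $Re_3=e_3$.

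\begin{step}
There is $\theta\in\boC^1(\R,\R)$, with $\theta'\to0$, such that \eqref{eq:loc} holds for $s=0$.
\end{step}

The function $t\mapsto\int_{-1}^1\check m(x+b(t),t)\,\overline{\check u(x)}\,dx$ is continuous. By Step 1, its modulus has a positive limit. Let $-\theta_0(t)$ be a continuous determination of its argument for large $t$. Step 1 shows that $m_{\theta_0(t)}(\cdot+b(t),t)\to u$ in $L^2_{\rm loc}$.

Let $q$ be the profile along $(t_n)$, and let $h_n\to h\in[0,1]$. Since $S_hq=q(\cdot-c^*h)$, Theorem \ref{thm:flow} $(ii)$ shows that $q$ is also the profile along $(t_n+h_n)$. As $\theta_0$ is continuous, it follows that $\theta_0(t+h)-\theta_0(t)\to0$ uniformly for $h\in[0,1]$. We take $\theta(t):=\int_t^{t+1}\theta_0$ for large $t$, and extend it to $\R$.

\begin{step}
End of the proof.
\end{step}

For $v_0=\pm\gamma$, the factor $a_=$ is trivial. Theorem \ref{thm:profile} $(i)$ then forces $|g_\pm|=|a_\pm|$ and $|a_q|=1$. In view of \eqref{eq:a}, this gives $|f_\pm(\pm\gamma t,t)|\to|a_\pm|$. On the other hand, Step 1 gives $|f_\pm(b(t)\pm L,t)|\to|a_\pm||f^u_\pm(\pm L)|$ for each $L>0$. Fix $\kappa\geq2$ with $a(i\kappa)\neq0$. By \eqref{eq:coer},
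$$\limsup_{t\to+\infty}N_0\big(m(\cdot,t);(-\gamma t,b(t)-L)\big)^2\leq-C_\kappa\log|f_-^u(-L,i\kappa)| ,$$
and the right-hand side tends to $0$ as $L\to\infty$. The same holds on $(b(t)+L,\gamma t)$, using $f_+$. The soliton is also small on these two intervals, and Step 2 applies on $(b(t)-L-1,b(t)+L+1)$. This proves \eqref{eq:cone} for $s=0$. Theorem \ref{thm:flow} $(iii)$ and \eqref{eq:upgrade} then give \eqref{eq:cone} for $0<s\leq1$. Together with Step 2, this implies \eqref{eq:loc}. \qed

\section{Proofs of the spectral estimates}

\subsection{Two lemmas}

The first lemma locates the direction of a decaying solution.

\begin{lem}\label{lem:ric}
There is an absolute constant $\epsilon^*>0$ with the following property. Let $m:\R\to\S^2$ be measurable, $z\in\HH$, $J=(-\infty,x_0)$ with $x_0\leq+\infty$, and let $\nu:J\to\S^2$ be Lipschitz. Set
$$r:=|\mu||Dm-\nu|+|\nu'|+\frac{|m_3|}{|z|},\qquad\epsilon:=\sup\Big\{\int_Ir:\ I\subset J\text{ an interval},\ |I|\leq\frac1{\Im\mu}\Big\}.$$
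If $\epsilon\leq\epsilon^*$, then \eqref{eq:sp} has a non-zero solution tending to $0$ at $-\infty$, and on $J$
\begin{equation}\label{eq:dir}
|\bn(x)-\nu(x)|\leq C\int_{-\infty}^xe^{-\Im\mu\,(x-y)}r(y)\,dy\leq C'\epsilon .
\end{equation}
The symmetric statement holds at $+\infty$, with $\bn+\nu$ in place of $\bn-\nu$.
\end{lem}

\begin{proof}
Let $G:J\to SU(2)$ solve $G'=\widehat{\nu\times\nu'}\,G$, with $G\sigma_3G^{-1}=\nu\cdot\sigma$ at one point, and hence at all points. By \eqref{eq:Wm}, the function $G^{-1}\psi$ solves a system with matrix $-\frac i2\mu\sigma_3+Q$, where
$$Q:=G^{-1}\widehat y\,G,\qquad y:=\mu(Dm-\nu)-\frac{m_3}ze_3-\nu\times\nu' .$$
Thus $|Q|\leq Cr$, and
\begin{equation}\label{eq:Q11}
Q_{11}=-Q_{22}=-\tfrac i2\,y\cdot\nu=\frac{i\mu}4|Dm-\nu|^2+\frac i{2z}m_3\nu_3 .
\end{equation}
The map
$$w\mapsto\int_{-\infty}^xe^{i\mu(x-x')}\big(Q_{21}-2Q_{11}w-Q_{12}w^2\big)(x')\,dx'$$
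is a contraction of the unit ball of $L^\infty(J)$ when $\epsilon$ is small. Its fixed point $w$ solves the Riccati equation of the system. Therefore
\begin{equation}\label{eq:psi}
\psi:=\exp\Big(-\frac{i\mu x}2+\int^x(Q_{11}+Q_{12}w)\Big)\,G\begin{pmatrix}1\\w\end{pmatrix}
\end{equation}
solves \eqref{eq:sp}. The mean of $|Q_{11}+Q_{12}w|$ on intervals of length $1/\Im\mu$ is at most $C\epsilon\Im\mu$, so $\psi$ decays at $-\infty$. Finally $|\bn-\nu|\leq2|w|$, which gives \eqref{eq:dir}.
\end{proof}

We always take $\nu:=D\bar m_h/|\bar m_h|$, where $\bar m_h(x):=\frac1h\int_{x-h}^xm$. If $|\bar m_h|\geq1/2$ on $J$, then
\begin{equation}\label{eq:r}
r\leq2|\mu||m-\bar m_h|+\frac2h|m-m(\cdot-h)|+\frac{|m_3|}{|z|} .
\end{equation}

The second lemma is a standard form of the maximum principle.

\begin{lem}\label{lem:max}
Let $g\not\equiv0$ be holomorphic on $\HH$, with $|g|\leq1$. Let $P\subset\R\cup\{\infty\}$ be a finite set containing $\infty$, which the boundary measure of $g$ does not charge. Let $h:\HH\to\C^N$ be holomorphic, with $gh$ bounded and $\limsup_{z\to\xi}|h(z)|\leq1$ for all $\xi\in\R\setminus P$. Then $|h|\leq1$ on $\HH$. Here $|\cdot|$ may be any norm.
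\end{lem}

\begin{proof}
Let $g_0$ be the quotient of $g$ by its Blaschke product. Then $g_0h$ is bounded, so the subharmonic function $\log^+|h|$ has the harmonic majorant $C-\log|g_0|$. Its least harmonic majorant is the Poisson integral of a measure. This measure is carried by $P$, by the boundary assumption. It is dominated by the measure of $C-\log|g_0|$, which does not charge $P$. Hence it vanishes.
\end{proof}

We also use the sub-mean value inequality on a disc, transported to $\HH$. For $g$ holomorphic with $|g|\leq1$, $z_1\in\HH$, and a bounded set $\Omega\subset\HH$, it gives the area estimate
\begin{equation}\label{eq:area}
\int_\Omega\big|\log|g|\big|\leq C_{\Omega,z_1}\big|\log|g(z_1)|\big| .
\end{equation}

\subsection{Proof of Proposition \ref{prop:jost}}

Let $K\subset\HH$ be compact, $h=1/2$ and $J=(-\infty,x_0)$. If $N_0(m;J)$ is small enough, depending on $K$, then $|\bar m_h|\geq1/2$ on $J$, and \eqref{eq:r} gives $\|r\|_{L^2(J)}\leq C_KN_0(m;J)$ for $z\in K$. So Lemma \ref{lem:ric} applies. The fixed point $w$ is holomorphic in $z$, tends to $0$ at $-\infty$, and satisfies $\|w\|_{L^2}\leq C_K\|r\|_{L^2}$. By \eqref{eq:Q11}, we have $|Q_{11}|\leq C_Kr^2$. We may therefore integrate from $-\infty$ in \eqref{eq:psi}. Once $G$ is fixed, the result does not depend on $K$ or $x_0$. This defines $f_-$, and
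\begin{equation}\label{eq:end}
-\log|f_-(x_0,z)|\leq C_KN_0(m;J)^2,\qquad\bn_--\nu\to0\ \text{ at }-\infty .
\end{equation}
Here $\bn_\pm$ is the direction of $f_\pm$. The construction of $f_+$ is symmetric. Monotonicity and the bound $|f_\pm|\leq1$ follow from \eqref{eq:norm}.

Wronskians are constant. So any solution which tends to $0$ along a sequence $x\to\pm\infty$ is a multiple of $\psi_\pm$. A holomorphic function of modulus $1$ is constant, and uniqueness follows. Statement $(ii)$ comes from the identity $\sigma_1\overline{U(1/\bar z)}\sigma_1=U(z)$.

For $(iii)$, the matrices $F_{m_n}$ are bounded, holomorphic in $z$, and Lipschitz in $x$ locally uniformly in $z$. A subsequence converges. The columns of the limit are bounded by $1$ and satisfy the same differential equations as $f_\pm$. They are therefore equal to $g_\pm f_\pm$, with $|g_\pm|\leq1$. If $d_0(m_n,m)\to0$, we pass to the limit in the inequality in \eqref{eq:end}, and then let $x_0\to-\infty$. This gives $|g_-|=1$, and likewise $|g_+|=1$. \qed

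\subsection{Proof of Proposition \ref{prop:coer}}

Set $M:=\frac12(\kappa+\kappa^{-1})$ and $p:=\big(m_1,m_2,-\sqrt{1-M^{-2}}\,m_3\big)$. The square root is at least $3/5$. At $z=i\kappa$, we have $\mu=iM$ and $U=\frac M2p\cdot\sigma$. For $f=e^{i\mu x/2}\psi$, a direct computation gives
\begin{equation}\label{eq:rho}
\begin{gathered}
\bn'=M\big(p-(p\cdot\bn)\bn\big),\\
\rho:=-\partial_x\log|f|=\frac M2(1-p\cdot\bn)=\frac M4|p-\bn|^2+\frac{m_3^2}{4M} .
\end{gathered}
\end{equation}
In particular $|\bn'|\leq M|p-\bn|$. Writing $p=\bn+(p-\bn)$, we get
$$\int_{I\cap(I-h)}|p(x+h)-p(x)|^2\,dx\leq3(2+h^2M^2)\int_I|p-\bn|^2\leq\frac{12(2+h^2M^2)}M\int_I\rho .$$
Since $\int_Im_3^2\leq4M\int_I\rho$, this proves \eqref{eq:coer}. For the other sign in $f$, we use $p+\bn$ in place of $p-\bn$. By \eqref{eq:a}, $\Var_\R\log|f_-|\leq A(\kappa)$, and \eqref{eq:tail} follows from the change of variable $|x-y|=2/\kappa$. \qed

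\subsection{Proof of Proposition \ref{prop:high}}\label{sub:high}

Let $z\in\Sigma_\gamma$ with $|z|\geq2$, and let $h:=1/\Im\mu$. Then $h\leq C_\gamma/|z|$ and $|\mu|h\leq C_\gamma$. Assume that $2h\leq\eta$. We have $|\bar m_h|\geq1-\osc_\eta(m)$. On an interval of length $h$, the means of $|m-\bar m_h|$ and $|m-m(\cdot-h)|$ are at most $4\osc_{2h}(m)$. By \eqref{eq:r}, with $J=\R$,
\begin{equation}\label{eq:eps}
\epsilon\leq C_\gamma\big(\osc_{2h}(m)+|z|^{-2}\big).
\end{equation}
If $\epsilon_\gamma$ is small enough, Lemma \ref{lem:ric} gives $|\bn_--\nu|+|\bn_++\nu|\leq1$ on $\R$. Since
$$|a|=\tfrac12|f_-||f_+||\bn_--\bn_+| ,$$
we obtain $a(z)\neq0$.

Now let $z=i\kappa$. Since $r\in L^2(\R)$, both $\bn_--\nu$ and $\bn_++\nu$ tend to $0$ at $+\infty$. The last formula shows that $|f_-|\to|a|$ there, that is,
\begin{equation}\label{eq:trace}
A(\kappa)=\int_\R\rho .
\end{equation}
By \eqref{eq:dir}, $\|\bn_--\nu\|_{L^2}\leq Ch\|r\|_{L^2}$. Moreover $|p-Dm|\leq C\kappa^{-2}|m_3|$ and $h\leq2/\kappa$. With \eqref{eq:r}, this gives
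$$\|p-\bn_-\|_{L^2}\leq C\omega_m(2/\kappa)+C\kappa^{-2}\|m_3\|_{L^2}.$$
Estimate \eqref{eq:upper} follows from \eqref{eq:rho} and \eqref{eq:trace}. \qed

\subsection{Proof of Proposition \ref{prop:comp}}

Fix $\kappa_1\geq2$ with $a(i\kappa_1)\neq0$. By \eqref{eq:coer}, $N_0(m_n;\R)$ is bounded for large $n$, and
$$\limsup_n\omega_{m_n}(2/\kappa)^2\leq C\kappa^{-1}\big|\log|a(i\kappa)|\big| .$$
Since $a$ is regular, the right-hand side can be made arbitrarily small. The Riesz-Fr\'echet-Kolmogorov theorem gives a subsequence converging in $L^2_{\rm loc}$. Its limit $q$ is in $\boE^0$ by Fatou's lemma. We then apply Proposition \ref{prop:jost} $(iii)$. As $|a_q|\geq|a|$, we have $q\in\boR$.

If $|g_-|\equiv1$, then \eqref{eq:coer} gives
$$\limsup_nN_0\big(m_n;(-\infty,-L)\big)^2\leq-C\log|f_-^q(-L,i\kappa_1)| ,$$
which tends to $0$ as $L\to\infty$. The same holds at $+\infty$ if $|g_+|\equiv1$. Hence $d_0(m_n,q)\to0$. \qed

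\section{Proofs of the rigidity results}

\subsection{Proof of Theorem \ref{thm:profile}}

Fix $x,y\in\R$. We write $f_\pm^n:=f_\pm(x_n+x,t_n)$, $f_\pm^0:=f_\pm(y,0)$ and $\Theta_n:=\Theta(x_n+x-y,t_n)$. Let $T_n\in\boG$ relate these two points as in \eqref{eq:fact}, and set $K_n:=e^{i\Theta_n}T_n$. This matrix is holomorphic on $\C^*$ and unitary on $\R^*$. By Cramer's rule, for every $\be\in\C^2$,
\begin{equation}\label{eq:key}
a\,K_n\be=\det(\be,f_+^0)\,f_-^n+e^{2i\Theta_n}\det(f_-^0,\be)\,f_+^n\qquad\text{on }\HH .
\end{equation}

\setcounter{step}{0}
\begin{step}
Statement $(i)$ holds.
\end{step}

Let $\Delta\subset\C^*$ be a closed disc on which $v<v_0$. By \eqref{eq:speed}, we have $|e^{2i\Theta_n}|\leq1$ on $\Delta\cap\HH$ for large $n$, and $e^{2i\Theta_n}\to0$ there. So on $\Delta\cap\HH$,
$$\|K_n\|\leq\frac2{|a|}\qquad\text{and}\qquad aK_n\to\Phi:=g_-\,f_-^q(x)\det(\,\cdot\,,f_+^0).$$
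The matrix $\Phi$ is holomorphic on all of $\HH$, with $\|\Phi\|=|g_-||f_-^q(x)||f_+^0|\leq1$.

Take first for $\Delta$ a small disc around a zero of $a_<$. Then $K_n$ is bounded on $\partial\Delta$, hence on $\Delta$, uniformly in $n$. So $\Phi/a$ has no pole there. Thus $\Phi/a_<$ is holomorphic on $\HH$.

Next, centre $\Delta$ at a point $\xi\in\R^*$ with $v(\xi)<v_0$. The function equal to $\log^+\|K_n\|$ on $\Delta\cap\HH$, and to $0$ on the rest of $\Delta$, is continuous and subharmonic. By \eqref{eq:area} it is bounded in $L^1(\Delta)$, hence bounded on the disc of half the radius, uniformly in $n$. It vanishes on the real axis. Comparing it with the harmonic measure of a half-circle, we get $\log^+\|K_n(z)\|\leq C\Im z$ near $\xi$, with $C$ independent of $n$. Since $|a|\leq|a_<|$, it follows that
$$\limsup_{z\to\xi}\|\Phi/a_<\|\leq1 .$$

The same bound holds at the points $\xi\in\R^*$ with $v(\xi)>v_0$. Indeed, the zeros and the boundary measure of $a_<$ stay away from such a point, so $|a_<|\to1$ there.

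We apply Lemma \ref{lem:max} with $g=a_<$ and $P=\{0,\infty\}\cup\{\xi\in\R^*:v(\xi)=v_0\}$. It gives
$$|g_-|\,|f_-^q(x)|\,|f_+(y,0)|\leq|a_<| .$$
Letting $x\to-\infty$ and $y\to+\infty$, we obtain $|g_-|\leq|a_<|$. The bound on $g_+$ is proved in the same way, using $e^{-i\Theta_n}T_n$ on the set where $v>v_0$.

\medskip
It follows that $|a_q|\geq|a_=|$. So the zeros of $a_q$ are eigenvalues of speed $v_0$, and its boundary measure is carried by the points of $\R^*$ of speed $v_0$, of which there are at most two. If $v_0=\pm\infty$, there are no such zeros or points. In the next two steps we assume that $v_0$ is finite, and we take $x=y=0$.

Given $\be\in\C^2$ and a linear form $\ell$ on $\C^2$, we set
$$X_n:=\det(\be,f_+^0)\,\ell(f_-^n),\qquad Y_n:=\det(f_-^0,\be)\,\ell(f_+^n),\qquad Z_n:=\ell(K_n\be).$$
Then \eqref{eq:key} reads $X_n+e^{2i\Theta_n}Y_n=aZ_n$. We differentiate with respect to the spectral variable and eliminate the exponential. This gives
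\begin{equation}\label{eq:H}
H_n:=X_n'Y_n-X_nY_n'-2i\Theta_n'X_nY_n=(aZ_n)'Y_n-aZ_n\big(Y_n'+2i\Theta_n'Y_n\big).
\end{equation}
Let $\vartheta:=\frac12\mu(v_0-\lambda)$. The functions $X_n$ and $Y_n$ are uniformly bounded, so that
\begin{equation}\label{eq:Hlim}
\frac{H_n}{t_n}\to-2i\vartheta'\,g_-g_+\,\Xi,\qquad\Xi:=\det(\be,f_+^0)\det(f_-^0,\be)\,\ell(f_-^q(0))\,\ell(f_+^q(0)),
\end{equation}
locally uniformly on $\HH$.

\begin{step}
The zeros of $a_q$ are simple.
\end{step}

Let $w$ be a zero of $a$ of order $l$, with $v(w)=v_0$. We have $2z\vartheta'=1+v_0\lambda-2\lambda^2$, and the roots of this polynomial in $\lambda$ are real. If $\vartheta'(w)=0$, then $|w|=1$, so $\lambda(w)=v(w)=v_0\in(-1,1)$ and $1-v_0^2=0$. This is absurd, so $\vartheta'(w)\neq0$. Choose $\be$ and $\ell$ with $\Xi(w)\neq0$. By \eqref{eq:H}, $H_n$ vanishes at $w$ to order at least $l-1$. By \eqref{eq:Hlim}, so does $g_-g_+$. Hence $a_q=a/(g_-g_+)$ vanishes to order at most one.

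\begin{step}
The boundary measure of $a_q$ has no atom.
\end{step}

Let $\xi\in\R^*$ with $\tau:=\tau_\xi(a)>0$. We use the variable $\zeta:=i/(z-\xi)$, and we read the derivatives in \eqref{eq:H} and \eqref{eq:Hlim} with respect to $\zeta$. The half-plane $\Re\zeta\geq1$ corresponds to a disc tangent to $\R$ at $\xi$, whose closure lies in $\C^*$. On this half-plane, Cauchy's estimates give
$$|X_n'|+|Y_n'|\leq C,\qquad|a|+|a'|\leq Ce^{-\tau\Re\zeta}.$$
Moreover $|\Theta_n'|\leq Ct_n$, while $Z_n$ and $Z_n'$ are bounded for each $n$. The first expression in \eqref{eq:H} shows that $|H_n|\leq Ct_n$. The second shows that $e^{\tau\zeta}H_n$ is bounded for each $n$. By the maximum principle,
$$|H_n|\leq Ct_n\,e^{-\tau(\Re\zeta-1)}\qquad\text{for }\Re\zeta\geq1,$$
with $C$ independent of $n$. Since $\vartheta'$ is a non-zero rational function, \eqref{eq:Hlim} and \eqref{eq:atom} give $\tau_\xi(g_-g_+\Xi)\geq\tau$, provided $\Xi\not\equiv0$.

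We claim that $\be$ and $\ell$, of norm one, can be chosen with $\Xi\not\equiv0$ and $\tau_\xi(\Xi)=0$. Let $f$ be a column of any Jost matrix. Suppose that two independent linear forms of $f(0,\cdot)$ are both $O(e^{-\tau'\Re\zeta})$, with $\tau'>0$. The coefficients of \eqref{eq:sp} are bounded near $\xi$, so $f(x,\cdot)=O(e^{-\tau'\Re\zeta})$ near $\xi$ for every $x$. By \eqref{eq:atom} and the bound $|f|\leq1$, we get $|f(x,z)|\leq e^{-\tau'\Re\zeta}$ on $\R\times\HH$. This contradicts the normalization of $f$. Each of the four factors of $\Xi$ therefore excludes at most one direction for $\be$ or $\ell$, and the claim follows.

Thus $\tau_\xi(g_-g_+)\geq\tau$, and $\tau_\xi(a_q)=0$.

\begin{step}
End of the proof.
\end{step}

We have shown that $a_q$ is a Blaschke product with simple zeros. If it has no zero, then $|f_-^q|\equiv1$, and $N_0(q;\R)=0$ by \eqref{eq:coer}. This proves $(ii)$.

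Let $w$ be a simple zero of $a=g_-g_+a_q$. Exactly one of the three factors vanishes at $w$. If it is $a_q$, then both norms in \eqref{eq:norming} have positive limits at $(x_n,t_n)$, so $x_n-v(w)t_n$ converges. Conversely, if this sequence is bounded, then \eqref{eq:norming} shows that $g_-(w)=0$ if and only if $g_+(w)=0$. So neither vanishes, and $a_q(w)=0$. This proves $(iii)$. \qed

\subsection{Proof of Corollary \ref{cor:cone}}

By \eqref{eq:osc}, \eqref{eq:a} and Proposition \ref{prop:high}, only finitely many eigenvalues have their speed in $[-\gamma,\gamma]$. Let $B$ be their Blaschke product, and let $a_-$ be the factor of $a$ with speeds below $-\gamma$. Fix $\kappa\geq2$ with $a(i\kappa)\neq0$. For any profile with $|v_0|\leq\gamma$, Theorem \ref{thm:profile} $(i)$ shows that $g_-/a_-$ is an inner divisor of $B$. Hence $\log|g_-(i\kappa)|$ belongs to a fixed finite set $\Lambda$.

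Let $\eps'>0$ be small. The function $x\mapsto\log|f_-(x,t,i\kappa)|$ is monotone. So the points of $(-\gamma t,\gamma t)$ at which its distance to $\Lambda$ is at least $\eps'$ form at most $\#\Lambda+1$ intervals. Their lengths are bounded as $t\to+\infty$. Otherwise, centring at midpoints, we would obtain a profile for which $\log|g_-(i\kappa)|+\log|f_-^q(x,i\kappa)|$ stays at distance at least $\eps'$ from $\Lambda$ for all $x$. This fails as $x\to-\infty$.

We remove these intervals, and also the remaining intervals of length less than $1$. On each interval $I$ that is left, $\Var_I\log|f_-|\leq2\eps'$. We conclude by \eqref{eq:coer}, Theorem \ref{thm:flow} $(iii)$ and \eqref{eq:upgrade}. \qed

\subsection{Proof of Proposition \ref{prop:sol}}\label{sub:sol}

We begin with $m=u_c$. Differentiating, one checks that the vector
$$y(x):=\big((1-c\lambda)\sech(kx),\ (c-\lambda)\tanh(kx),\ \mu k\sech(kx)\big)$$
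satisfies $y'=(Wu_c)\times y$. So the bounded matrix $y\cdot\sigma$ maps solutions of \eqref{eq:sp} to solutions, and $f_\pm$ are eigenvectors of it. The eigenvalues are $y\cdot\bn_\pm$, and they do not depend on $x$. By \eqref{eq:end} and its analogue at $+\infty$, $\bn_\pm\to-e_2$ as $x\to\pm\infty$, so they equal $\pm(\lambda-c)$. At $x=0$, this gives
\begin{equation}\label{eq:Gamma}
\Gamma_\pm(0,z)=\frac{\pm(\lambda-c)-\mu k}{1-c\lambda} .
\end{equation}
The map $z\mapsto\lambda$ is conformal from $\HH$ onto $\C\setminus\big((-\infty,-1]\cup[1,\infty)\big)$. Hence the denominator does not vanish, and $z_c$ is the only eigenvalue. It is simple, and $\chi(0)=-2/k<0$. The travelling wave $u_c(x-ct)$ has $u_c$ as a limit profile, so $a_{u_c}$ is a Blaschke product by Theorem \ref{thm:profile}. Thus $|a_{u_c}|=|B_{z_c}|$. The assertions about $Ru_c(\cdot-y)$ follow from the action of $\boO$ described before the proposition.

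Conversely, assume that $|a_q|=|B_{z_c}|$. At $z_c$, we have $f_-^q=\alpha e^{-kx}f_+^q$ for some $\alpha\neq0$, and a similar relation for $u_c$. We translate $q$ and multiply a column of $F_q$ by a unimodular constant, so that $F_q(x,z_c)$ and $F_{u_c}(x,z_c)$ have the same kernel for all $x$. Then $G:=F_qF_{u_c}^{-1}$ has no pole at $z_c$, and it is bounded on $\HH$.

A matrix whose columns have norm at most $1$ and whose determinant is unimodular is unitary. So $G$ has unitary boundary values, and $\|G\|\leq1$. As $|\det G|=1$, the matrix $G$ is unitary on all of $\HH$, hence independent of $z$. Differentiating $F_q=G(x)F_{u_c}$, we get
$$U_q=G'G^{-1}+GU_{u_c}G^{-1} .$$
We compare the coefficients of $z^0$, $z^{-1}$ and $z$, using \eqref{eq:Wm}. The first gives $G'=0$. The others give $q=Ru_c$ and $Dq=RDu_c$ for a fixed $R\in SO(3)$. Subtracting, we find $q_3e_3=[u_c]_3Re_3$, so $R\in\boO$. \qed

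\subsection{Proof of Proposition \ref{prop:eig}}

It suffices to consider a sequence $m_n\in\boE^0$ with $\delta_n:=d_*(m_n,u_c)\to0$. Comparing means on overlapping intervals, we see that $m_n\to u_c$ in $L^1_{\rm loc}$. Since $|u_c'|\leq1$, we have $\osc_\eta(m_n)\leq\eta+\delta_n$. So \eqref{eq:small} holds for large $n$. By Proposition \ref{prop:high} and \eqref{eq:a}, the eigenvalues of $m_n$ in $\Sigma_\gamma$ lie in a fixed compact subset of $\HH$.

Let $z_n\to z\in\HH$. We apply Lemma \ref{lem:ric} to $m_n$ at $z_n$, with $h=1/2$ and $J=(-\infty,-L)$. By \eqref{eq:r}, we have $\epsilon\leq C_z(\delta_n+e^{-kL})$ when $n$ and $L$ are large. Normalize the decaying solutions to have norm one at $x=0$. Any limit $\psi$ of a subsequence solves \eqref{eq:sp} for $u_c$ at $z$. By \eqref{eq:dir}, its direction tends to $-e_2$ at $-\infty$. By \eqref{eq:norm}, $\partial_x\log|\psi|\to\frac12\Im\mu$ there. So $\psi$ decays at $-\infty$, and it is a multiple of $\psi_-$. The same argument applies at $+\infty$.

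This shows that the functions $\Gamma_\pm(0,\cdot)$ of $m_n$ converge to \eqref{eq:Gamma}, locally uniformly on $\HH$. Where these functions are finite, the eigenvalues are the zeros of $\Gamma_+-\Gamma_-$, with the same multiplicities. By Hurwitz's theorem, for large $n$ there is exactly one eigenvalue in $\Sigma_\gamma$. It is simple and tends to $z_c$. It lies on the unit circle, because $\Sigma_\gamma$ and $|a|$ are invariant under $z\mapsto1/\bar z$. Finally, $\chi(0)\to-2/k$. \qed

\section{Proof of Theorem \ref{thm:sharp}}

\subsection{Orbital stability}

\begin{lem}\label{lem:conc}
Let $m_n\in\boE^0$ satisfy $|a_{m_n}|\to|B_{z_c}|$ locally uniformly. Along a subsequence, there are $x_n\in\R$ and $R\in\boO$ such that $d_0(Rm_n(\cdot+x_n),u_c)\to0$.
\end{lem}

\begin{proof}
By Hurwitz's theorem, $m_n$ has an eigenvalue $z_n\to z_c$. We translate $m_n$ so that $|f_-|=|f_+|$ at $(0,z_n)$, and we apply Proposition \ref{prop:comp}. Then $|g_-g_+a_q|=|B_{z_c}|$, and $g_-(z_c)=0$ if and only if $g_+(z_c)=0$. The zero is simple, so $a_q(z_c)=0$. Hence $|g_\pm|\equiv1$ and $|a_q|=|B_{z_c}|$. The convergence holds for $d_0$, and Proposition \ref{prop:sol} identifies $q$.
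\end{proof}

If $d_0(m_n^0,u_c)\to0$, then $|a_{m_n^0}|\to|B_{z_c}|$ by Proposition \ref{prop:jost} $(iii)$. Since $a$ is conserved, the lemma applies to $S_{t_n}m_n^0$ for any times $t_n$. Statement $(i)$ follows by contradiction.

\subsection{A soliton carrying a narrow breather}

We use the classical dressing construction (see \cite{FT,TU}).

\begin{lem}\label{lem:dress}
Let $\{w_1,\dots,w_J\}\subset\HH$ be a set of distinct points, invariant under $z\mapsto1/\bar z$, and let $B:=\prod_jB_{w_j}$. There exists a smooth map $m\in\boE$ with $|a_m|=|B|$.
\end{lem}

\begin{proof}
Let $\Psi(x,z):=e^{-i\mu x\sigma_1/2}$ and $\be_0:=(1,i)^T$. We define $\Pi:=\Pi_J\cdots\Pi_1$ inductively by
$$\Pi_j:=I+\Big(\frac{B_{w_j}(z)}{B_{w_j}(1)}-1\Big)P_j(x),$$
where $P_j(x)$ is the orthogonal projection onto the line spanned by $(\Pi_{j-1}\cdots\Pi_1\Psi)(x,w_j)\be_0$. The matrix $\Pi$ is smooth in $x$ and rational in $z$. It is a contraction on $\HH$, it is unitary on $\R\cup\{\infty\}$, and
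$$\Pi(x,1)=I,\qquad\det\Pi=B/B(1),\qquad\ker\Pi(x,w_j)=\C\,\Psi(x,w_j)\be_0 .$$
These properties determine $\Pi$: as in Subsection \ref{sub:sol}, the quotient of two such matrices is independent of $z$. Since $\sigma_1\overline{\be_0}=-i\be_0$, the matrix $\sigma_1\overline{\Pi(x,1/\bar z)}\sigma_1$ has the same properties. It is therefore equal to $\Pi$.

Consider the traceless rational matrix
$$\tilde U:=\partial_x(\Pi\Psi)(\Pi\Psi)^{-1}=(\partial_x\Pi)\Pi^{-1}-\tfrac i2\mu\,\Pi\sigma_1\Pi^{-1} .$$
It has no pole at $w_j$. Indeed, the residue of $(\Pi\Psi)^{-1}$ there has range $\C\be_0$, which $\partial_x(\Pi\Psi)$ annihilates. It is skew-Hermitian on $\R^*$, so by reflection it has no pole in the lower half-plane. Hence
$$\tilde U=\frac z2\widehat{\tilde q}-\frac1{2z}\widehat q+\widehat y,$$
where $q(x),\tilde q(x)\in\S^2$ and $y(x)\in\R^3$ are smooth. The symmetry $\tilde U(z)=\sigma_1\overline{\tilde U(1/\bar z)}\sigma_1$ gives $\tilde q=Dq$ and $y=y_3e_3$. Let $\varphi'=-y_3$, $G:=\exp(\varphi\,\widehat{e_3})$ and $m:=q_\varphi$. By \eqref{eq:Wm}, the matrix $G\Pi\Psi$ solves \eqref{eq:sp} for $m$.

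Set $\phi_\pm:=2^{-1/2}G\Pi\,(1,\mp1)^T$. Then $e^{\pm i\mu x/2}\phi_\pm$ solve \eqref{eq:sp}, $|\det(\phi_-,\phi_+)|=|B|$, and $|B|\leq|\phi_\pm|\leq1$. Since $\log|B(i\kappa)|=O(1/\kappa)$, estimate \eqref{eq:coer} gives $m_3\in L^2$ and $\omega_m(h)=O(h)$. So $m\in\boE$. We can now write $\phi_\pm=g_\pm f_\pm$, with $|g_\pm|\leq1$ and $|B|=|g_-g_+a_m|$. As $\be_0$ is not an eigenvector of $\sigma_1$, the vectors $\phi_\pm$ do not vanish at $w_j$. So $a_m(w_j)=0$ for all $j$, and $|a_m|=|B|$.
\end{proof}

We now prove $(ii)$. By \eqref{eq:speed}, for each integer $n\geq2$ there is $w_n\in\HH$ with $|w_n|=n$ and $v(w_n)=c$. Lemma \ref{lem:dress} provides a smooth $m_n\in\boE$ with
$$|a_{m_n}|=|B_{z_c}B_{w_n}B_{1/\bar w_n}| .$$
This tends to $|B_{z_c}|$ locally uniformly. By Lemma \ref{lem:conc}, after extracting a subsequence and applying symmetries, we have $d_0(m_n,u_c)\to0$.

For any $w\in\HH$, we have $|B_w(i\kappa)|\geq\big|\kappa-|w|\big|/(\kappa+|w|)$. Hence
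$$-\int_2^\infty\log|a_{m_n}(i\kappa)|\,\frac{d\kappa}\kappa\leq3\int_0^\infty\log\Big|\frac{\kappa+1}{\kappa-1}\Big|\,\frac{d\kappa}\kappa<\infty .$$
By \eqref{eq:tail}, the sequence is bounded in $\boE^{1/2}$. It is therefore $s$-equicontinuous for $0<s<1/2$, and $d_s(m_n,u_c)\to0$ by \eqref{eq:upgrade}.

Fix $n$. The three eigenvalues of $m_n$ are simple and have the same speed $c$. By Theorem \ref{thm:profile} $(iii)$, every limit profile of the solution issued from $m_n$ has either three eigenvalues or none. A soliton has exactly one. Since $\boO$ is compact, this completes the proof of Theorem \ref{thm:sharp}. \qed

\appendix
\section{Construction and weak continuity of the flow}

We prove Theorem \ref{thm:flow}, using only the results of Section 3 and the following existence theorem. Every datum in $\boE$ gives rise to a weak solution of \eqref{LL} on $\R_+$ with bounded energy (\cite{SSB}; see \cite[Theorem 2.1]{deLaire} for the anisotropic equation). The symmetry $m(x,t)\mapsto-m(x,-t)$ provides negative times.

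For $q,\tilde q\in\boR$, we write $q\overset t\longrightarrow\tilde q$ if there is $T\in\boG$ such that $TF_q(0)e^{i\Theta(0,t)\sigma_3}$ is the value at $x=0$ of a Jost matrix of $\tilde q$. This relation composes, with addition of the times, and it implies $|a_{\tilde q}|=|a_q|$. Let $T_q(x)\in\boG$ be the fundamental matrix of \eqref{eq:sp} for $q$, with $T_q(0)=I$. Then
\begin{equation}\label{eq:Tq}
F_q(x)=T_q(x)F_q(0)e^{i\Theta(x,0)\sigma_3}.
\end{equation}

\setcounter{step}{0}
\begin{step}
Given $q$ and $t$, there is at most one $\tilde q$ with $q\overset t\longrightarrow\tilde q$.
\end{step}

Consider two such maps $q_1$ and $q_2$, with loops $T_1$ and $T_2$. For each $x$, we have
$$G:=T_{q_2}(x)T_2\big(T_{q_1}(x)T_1\big)^{-1}=F_{q_2}(x)F_{q_1}(x)^{-1}.$$
So $G\in\boG$, and $a_qG$ is bounded on $\HH$. Lemma \ref{lem:max}, with $P=\{0,\infty\}$, gives $\|G\|\leq1$ on $\HH$. Since $\|G(\bar z)\|=\|G(z)\|$, the same bound holds on $\C^*$, and $G$ is constant in $z$. The condition at $z=\pm1$ gives $G^2=I$, so $G=\pm I$. The sign is continuous in $x$. Hence $T_{q_1}=T_{q_2}$, and $q_1=q_2$.

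\begin{step}
Let $q_n\overset{t_n}\longrightarrow\tilde q_n$, where $q_n\to q$ and $t_n\to t$ as in Theorem \ref{thm:flow} $(ii)$. Then $\tilde q_n$ converges in $L^2_{\rm loc}$ to a map $\tilde q$ with $q\overset t\longrightarrow\tilde q$. If $d_0(q_n,q)\to0$, then $d_0(\tilde q_n,\tilde q)\to0$.
\end{step}

The loops satisfy $1\leq\|T_n\|\leq2e^{|\Im\Theta(0,t_n)|}/|a_{q_n}|$ on $\HH$. By \eqref{eq:area} and reflection, the subharmonic functions $\log\|T_n\|$ are bounded in $L^1_{\rm loc}(\C^*)$, hence locally bounded. Along a subsequence, $T_n\to T\in\boG$. By Proposition \ref{prop:comp}, we may also assume that $\tilde q_n\to\tilde q\in\boR$ and that
$$TF_q(0)\diag(g_-,g_+)\,e^{i\Theta(0,t)\sigma_3}=F_{\tilde q}(0)\diag(\tilde g_-,\tilde g_+).$$
The four functions $g_\pm$ and $\tilde g_\pm$ have modulus between $|a|$ and $1$, so they are regular. By \eqref{eq:Tq},
$$\frac{\tilde g_\pm}{g_\pm}f_\pm^{\tilde q}(x)=e^{\mp i\Theta(x,t)}\,T_{\tilde q}(x)\,T\,f_\pm^q(0).$$
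The right-hand side is holomorphic on $\HH$, and the upper limit of its norm is at most $1$ at every point of $\R^*$. By Lemma \ref{lem:max}, its norm is at most $1$. Letting $x\to\pm\infty$, we get $|\tilde g_\pm|\leq|g_\pm|$. Exchanging $q$ and $\tilde q$ gives equality. So $\tilde g_\pm/g_\pm$ are unimodular constants, and $q\overset t\longrightarrow\tilde q$.

By Step 1, the whole sequence converges. If $d_0(q_n,q)\to0$, then $|\tilde g_\pm|=|g_\pm|\equiv1$, and Proposition \ref{prop:comp} gives the last assertion.

\begin{step}
A weak solution $m$ with bounded energy satisfies $m(\cdot,0)\overset t\longrightarrow m(\cdot,t)$.
\end{step}

Such a solution is continuous in $(x,t)$, and $j\in L^\infty_tL^2_x$. By \eqref{eq:zc}, $\partial_tU-\partial_xV+[U,V]=0$ in the sense of distributions. Let $U^\eps$ and $V^\eps$ be mollifications in $(x,t)$. Their curvature is $\Omega^\eps=[U^\eps,V^\eps]-[U,V]^\eps$, which tends to $0$ in $L^1_{\rm loc}$. Choose $x_0$ and a sequence $\eps\to0$ such that $j^\eps(x_0,\cdot)$ converges in $L^1_{\rm loc}$.

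Define $T^\eps(x,t)\in\boG$ by solving first $\partial_tT^\eps=V^\eps T^\eps$ on the line $x=x_0$, with $T^\eps(x_0,0)=I$, and then $\partial_xT^\eps=U^\eps T^\eps$. These matrices converge locally uniformly to some $T(x,t)\in\boG$. The defect $\Delta^\eps:=\partial_tT^\eps-V^\eps T^\eps$ vanishes at $x_0$ and solves
$$\partial_x\Delta^\eps=U^\eps\Delta^\eps+\Omega^\eps T^\eps ,$$
so it tends to $0$ in $L^1_{\rm loc}$. Hence $\partial_xT=UT$ and $\partial_tT=VT$. We multiply $T$ on the right by a fixed loop so that $T(0,0)=I$.

Fix $z\in\HH$ and $t$, and let $\psi:=Tf_-^{m(\cdot,0)}(0)$. For almost every $x$ and every $t'$,
\begin{equation}\label{eq:time}
\log|\psi(x,t')|-\log|\psi(x,0)|=\frac12\int_0^{t'}\Im\big(W^\sharp m-Wj\big)\cdot\bn\,(x,\tau)\,d\tau .
\end{equation}
Since $j\in L^\infty_tL^2_x$, we can choose such points $x_l\to-\infty$ with $\int_0^t|j(x_l,\tau)|\,d\tau\to0$. By \eqref{eq:time}, $\psi(x_l,\tau)\to0$ for each $\tau$ between $0$ and $t$. So $\psi(\cdot,\tau)$ is a multiple of the solution $\psi_-$ of $m(\cdot,\tau)$. By \eqref{eq:end} and the finiteness of the energy, $\bn-m\to0$ and $m_3\to0$ as $x\to-\infty$, for each $\tau$. By dominated convergence, the right-hand side of \eqref{eq:time} at $(x_l,t)$ tends to $-\frac t2\Im(\mu\lambda)$. This means that $|e^{i\Theta(x_l,t)}\psi(x_l,t)|\to1$. Hence $e^{i\Theta}\psi$, which is holomorphic in $z$, is the first column of a Jost matrix of $m(\cdot,t)$. The second column is treated in the same way.

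\begin{step}
The flow exists, is unique, and satisfies $(i)$ and $(ii)$.
\end{step}

The set $\boE$ is dense in $\boE^0$. Indeed, for $L$ large, replace $m$ by $\bar m_h/|\bar m_h|$, with $h=1/2$, on $|x|\geq L$. On $[-L,L]$, replace it by a Lipschitz map into $\S^2$ which has the matching end values and is close to $m$ in $L^2$. The total change is small in $L^2(\R)$.

Let $m^0\in\boR$. We approximate it by maps of $\boE$, and we apply the existence theorem, Proposition \ref{prop:jost} $(iii)$ and Steps 2 and 3. This gives a map $S_tm^0\in\boR$ with $m^0\overset t\longrightarrow S_tm^0$. Step 1 gives the group law. Step 2 gives continuity and $(ii)$. Statement $(i)$ follows from \eqref{eq:Tq}. Uniqueness of the flow, and its commutation with the symmetries, follow by density.

\begin{step}
Statement $(iii)$ holds.
\end{step}

Let $0<s<1$. For $m^0\in\boE^s$, Plancherel's formula gives $\int_0^1\omega_{m^0}(h)^2h^{-1-2s}\,dh<\infty$. The function $A$ has only isolated logarithmic singularities. So \eqref{eq:upper} gives $\int_2^\infty\kappa^{2s-2}A(\kappa)\,d\kappa<\infty$. Boundedness and equicontinuity now follow from \eqref{eq:coer}, \eqref{eq:tail} and the conservation of $A$.

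Let $m^0\in\boE^{1/2}$. For $h$ small, the maps $\bar m^0_h/|\bar m^0_h|$ belong to $\boE$, and they converge to $m^0$ for $d_0$ as $h\to0$. Their moduli $\omega$, their oscillations and the $L^2$ norms of their third components are at most constant multiples of those of $m^0$. So \eqref{eq:upper} holds for them with a common right-hand side and a common range of $\kappa$, and the union of their orbits is $\frac12$-equicontinuous. By \eqref{eq:upgrade}, these orbits converge to $m$ in $H^{1/2}_{\rm loc}$, locally uniformly in time. The product $m\times\partial_xm$ is continuous from $H^{1/2}_{\rm loc}$ to distributions. Hence $m$ solves the equation.

Finally let $s=1$. We use the notation of \eqref{eq:rho}, with $\bn=\bn_-$ and $\phi:=p\cdot\bn$. From \eqref{eq:rho} we compute
$$|\bn'|^2+m_3^2=2M(1+\phi)\rho,\qquad p'\cdot\bn'=\frac1{2M}\big(|\bn'|^2\big)'+\phi|\bn'|^2 .$$
Let $\kappa\to\infty$. By \eqref{eq:dir}, \eqref{eq:eps} and \eqref{eq:upper}, we have $\|\bn-Dm\|_{L^\infty}\to0$ and $MA(\kappa)=O(1)$, uniformly on sets of bounded energy. In particular $\phi\to1$ uniformly. Using \eqref{eq:trace}, we obtain
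\begin{gather}
\int_\R\big(|\bn'|^2+m_3^2\big)\leq4MA(\kappa),\label{eq:E1}\\
\int_\R|p'-\bn'|^2=\int_\R|p'|^2-\int_\R(2\phi-1)|\bn'|^2=2E(m)-4MA(\kappa)+o(1),\label{eq:E2}
\end{gather}
with the same uniformity. By weak lower semicontinuity, \eqref{eq:E1} gives $\liminf2MA(\kappa)\geq E(m)$, while \eqref{eq:E2} gives $\limsup2MA(\kappa)\leq E(m)$. So $E(m)=\lim2MA(\kappa)$, and the energy is conserved.

By \eqref{eq:E2} again, $\|Dm'-\bn'\|_{L^2}\to0$ as $\kappa\to\infty$, uniformly in time. For fixed large $\kappa$, \eqref{eq:rho} shows that $\bn''$ is bounded in $L^2$, uniformly in time. The orbit is therefore $1$-equicontinuous. This completes the proof of Theorem \ref{thm:flow}. \qed

\end{document}
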